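\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,enumitem,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{lemma}{section}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\bW}{\mathbf W}
\newcommand{\tw}{\tilde w}
\newcommand{\fc}{\mathfrak c}
\newcommand{\p}{\partial}

\begin{document}

\title{Sharp well-posedness for 1D cubic quasilinear Schr\"odinger flows: large data and the endpoint}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ifrim and Tataru proved that 1D quasilinear Schr\"odinger equations with cubic nonlinearities are locally well-posed for small data in $H^s$, $s>1$. They conjectured that smallness is not needed and that generic equations are ill-posed for $s<1$. The endpoint $s=1$ was left open.

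Our first result is local well-posedness for \emph{data of any size and all $s\geq 1$}, with a lifespan which depends only on the $H^1$ norm. When the metric also depends on $\p_x u$, the same holds for $s\geq 2$. For a class of Hamiltonian flows this gives global well-posedness for large data in the energy space.

Our second result is norm inflation for generic equations and every $s<1$. Thus the range $s\geq1$ is exact.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We consider quasilinear Schr\"odinger equations on the real line with cubic nonlinearities, and ask in which Sobolev spaces they are locally well-posed.

The general local theory for quasilinear Schr\"odinger equations goes back to Kenig--Ponce--Vega~\cite{KPV}, who worked with smooth and decaying data. Marzuola--Metcalfe--Tataru showed that cubic problems can be solved in $H^s$ with no decay assumption, first for small data~\cite{MMT2} and then for large data~\cite{MMT3}. In one dimension, Ifrim--Tataru~\cite{IT} gained a full derivative over these results when the data is small. Their paper raises three questions about this theorem: whether it holds for large data, whether it holds at the endpoint, and whether it fails below the endpoint. These questions are our subject.

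\subsection{Local solutions}
We study the two problems of \cite{IT}, namely
\begin{equation}\tag{QNLS}\label{qnls}
iu_t+g(u)\,u_{xx}=N(u,u_x),\qquad u(0)=u_0,
\end{equation}
where $N$ is a polynomial of degree at most two in $u_x,\bar u_x$, and
\begin{equation}\tag{DQNLS}\label{dqnls}
iu_t+g(u,u_x)\,u_{xx}=N(u,u_x),\qquad u(0)=u_0.
\end{equation}
Here $u:\R\times\R\to\C$, the functions $g>0$ and $N$ are smooth in the real sense, and $g(0)=1$.

\begin{definition}
The equation is \emph{cubic} if $g-1$ vanishes to second order and $N$ vanishes to third order at the origin. We set $s_0=1$ for \eqref{qnls} and $s_0=2$ for \eqref{dqnls}.
\end{definition}

All equations in this paper are cubic. To our knowledge the best earlier results for this class are the following two, for large and for small data respectively.

\begin{theorem}[{\cite[Theorem 1.3]{MMT3}}]\label{t:mmt}
Both problems are locally well-posed in $H^s$ for $s>s_0+1$, and higher regularity is propagated. In particular, each $u_0\in H^\infty$ generates a unique local solution which is continuous with values in $H^\infty$.
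\end{theorem}

The nontrapping hypothesis of \cite{MMT3} is automatic in one dimension. The last sentence of the theorem is the only part that we use.

\begin{theorem}[{\cite[Theorem 2]{IT}}]\label{t:it}
Both problems are locally well-posed for small data in $H^s$, $s>s_0$.
\end{theorem}

For related work we mention the energy method of Shao--Zhou~\cite{SZ}, and the characterization by Kondo--Okamoto~\cite{KO} of the semilinear equations which are well-posed for $s>5/2$.

Our main result removes the smallness from Theorem~\ref{t:it}, as predicted by \cite[Conjecture~4]{IT}, and includes the endpoint.

\begin{theorem}\label{t:local}
Consider either \eqref{qnls} or \eqref{dqnls}. For each $M>0$ there is $T=T(M)>0$ such that the following holds for all $s\geq s_0$ and all $u_0\in H^s$ with $\|u_0\|_{H^{s_0}}<M$.
\begin{enumerate}[label=(\roman*)]
\item There is a solution $u\in C([-T,T];H^s)$ with $\p_x^{s_0}u\in L^4_{t,x}$ and $\|u\|_{L^\infty H^s}\leq C(\|u_0\|_{H^s})$. It is smooth if $u_0\in H^\infty$.
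\item This solution is the unique limit of smooth solutions, and the map $u_0\mapsto u$ is continuous from $H^s$ to $C([-T,T];H^s)$.
\item If $s>s_0$, then on bounded subsets of $H^s$ we have the weak Lipschitz bound
\begin{equation}\label{lip}
\|u-u'\|_{L^\infty L^2}\lesssim\|u_0-u_0'\|_{L^2}.
\end{equation}
\end{enumerate}
\end{theorem}

No symmetry, sign condition or conservation law is assumed.

\subsection{Global solutions in the energy space}
By Theorem~\ref{t:local}, a solution can be continued for as long as its $H^{s_0}$ norm stays bounded. For Hamiltonian equations of type \eqref{qnls} this is the energy norm.

\begin{theorem}\label{t:global}
Let $g,F$ be smooth real functions on $[0,\infty)$ with $g(0)=1$, $\inf g>0$, $F(0)=F'(0)=0$, and $F(\rho)\geq-C(\rho+\rho^q)$ for some $1\le q<3$. Then
\begin{equation}\label{ham}
iu_t+g(|u|^2)u_{xx}+g'(|u|^2)\,\bar u\,u_x^2=F'(|u|^2)u
\end{equation}
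is globally well-posed in $H^s$ for all $s\geq1$, with no restriction on the size of the data. The solutions are bounded in $H^1$, uniformly in time.
\end{theorem}

The global theorem of \cite{IT} is of a different nature. It needs no conservation law and gives dispersive bounds, but it requires a defocusing nonlinearity and small data in $H^s$, $s>s_0$. We do not address the endpoint case of that theorem.

\subsection{Ill-posedness below the threshold}
The obstruction below $s_0$ is the self-interaction of a wave packet, as suggested in \cite{IT}. Its strength is measured by one number.

\begin{definition}
For \eqref{qnls}, let $a_1(u)$ and $a_2(u)$ be the coefficients of $u_x^2$ and $|u_x|^2$ in $N$, and set
\[
\kappa=(\p_u\p_{\bar u}g-\p_{\bar u}a_1+\p_ua_2)(0)\in\C.
\]
For \eqref{dqnls} with $g=g(u,p)$, set $\kappa=\p_p\p_{\bar p}g(0)\in\R$.
\end{definition}

\begin{theorem}\label{t:ill}
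Let $s<s_0$ and $K>1$.

a) For \eqref{qnls} with $\Im\kappa\neq0$, there are a time $|t_1|\leq1/K$ and a smooth solution with
\[
\|u(0)\|_{H^s}\leq1/K,\qquad \|u(t_1)\|_{H^s}\geq K.
\]

b) For either equation with $\kappa\neq0$, there are a time $|t_1|\leq 1/K$ and two smooth solutions, of $H^s$ norm at most $1/K$ between the times $0$ and $t_1$, with
\[
\|u(t_1)-u'(t_1)\|_{L^2}\geq K\|u(0)-u'(0)\|_{L^2}>0.
\]
\end{theorem}

In part (a) the time $t_1$ has the sign of $\Im\kappa$. The condition $\Im\kappa\ne0$ excludes only a real hyperplane in the space of cubic Taylor coefficients. Hence a generic equation \eqref{qnls} is well-posed in $H^s$ on intervals $[-T,T]$ \emph{if and only if} $s\geq1$. This proves \cite[Conjecture~3]{IT} for \eqref{qnls}.

When $\kappa$ is real, and in particular for \eqref{dqnls}, we prove less. Part (b) shows that \eqref{lip}, which is among the conclusions of \cite{IT}, fails for $s<s_0$. We do not claim that continuity fails. Indeed, for semilinear conservative models a-priori bounds are known to persist below the wave packet threshold~\cite{IMT}.

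\subsection{Outline of the paper}
Section~\ref{s:not} fixes the notation. In Section~\ref{s:boot} we rescale the problem and state the two estimates behind Theorem~\ref{t:local}. The remaining sections are organized as follows.

\medskip
\emph{An exact reduction.} In Section~\ref{s:flat} we flatten the metric by a change of coordinates. This device is taken from \cite{BP,IT}, but we apply it to the full metric instead of its frequency truncations. We then remove the derivative terms from the nonlinearity, using a gauge transformation in the tradition of \cite{HO,CSU} and a normal form correction \cite{Sh}. Because these steps are exact, all errors gain a small factor even for large data. What is left is a nonlocal transport term.

\medskip
\emph{Bilinear bounds.} In Section~\ref{s:bi} we prove bilinear $L^2$ bounds with an interaction functional. This follows \cite{PV,IT1,IT}; compare also the div-curl method discussed in \cite{SZ}. We only need the mass density.

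\medskip
\emph{Lossless Strichartz estimates.} The transport term is not perturbative, and is treated in Section~\ref{s:str}. We decompose in frequency on the unit scale, as in \cite{IT1}, and bound the modulus of each piece along straight tubes. This gives an $L^4$ bound with no loss, and replaces the parametrix used in \cite{IT}.

\medskip
\emph{Local well-posedness.} In Section~\ref{s:lwp} we close the a-priori bounds and study the linearized equation. At the endpoint our linearized bound loses a small power of the frequency. As in Yudovich's uniqueness argument \cite{Yu}, such a loss can be afforded.

\medskip
\emph{Ill-posedness.} Section~\ref{s:ill} combines a modulation approximation in the spirit of \cite{KSM} with the small dispersion method of Christ--Colliander--Tao~\cite{CCT}.

\section{Notations and preliminaries}\label{s:not}

We write $\|\cdot\|_p$ for spatial norms and $\|\cdot\|_{L^p}$ for space-time norms. A \emph{smooth} solution, or wave, is smooth in time with values in $H^\infty$. On subintervals of $[0,1]$ we use the dual pair
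\[
S=L^\infty L^2\cap L^4,\qquad S'=L^1L^2+L^{4/3}\supset L^2 .
\]

\subsection{The Littlewood--Paley decomposition}
As in \cite{IT} we take a dyadic step close to one, namely $\fc=1.01$. Let $0\leq\chi_0\leq1$ be smooth and even, equal to $1$ on $[-1,1]$ and supported in $[-\fc,\fc]$. For $\mu>0$ set $P_{\leq\mu}=\chi_0(D/\mu)$ and $P_{>\mu}=1-P_{\leq\mu}$. Dyadic frequencies range over $1,\fc,\fc^2,\dots$, with $P_1=P_{\leq1}$ and $P_\lambda=P_{\leq\lambda}-P_{\leq\lambda/\fc}$. We write $f_\lambda=P_\lambda f$, and similarly $f_{\leq\mu}$, $f_{>\mu}$. The Littlewood--Paley and Minkowski inequalities give
\begin{equation}\label{LP}
\|f\|_S^2\lesssim\sum\|f_\lambda\|_S^2,\qquad \sum\|f_\lambda\|_{S'}^2\lesssim\|f\|_{S'}^2 .
\end{equation}

For $\lambda>1$, a \emph{$\lambda$-wave} is a smooth function with Fourier support in one of the two intervals $\pm[\fc^{-3}\lambda,\fc^3\lambda]$. Let $\tilde P_\lambda^\pm$ be smooth cutoffs to these intervals, equal to $1$ on $\pm[\fc^{-2}\lambda,\fc^2\lambda]$, and let $f_\lambda^\pm=\tilde P^\pm_\lambda f_\lambda$. Two dyadic frequencies are \emph{separated} if one is at least $\fc^7$ times the other.

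\subsection{Translations and multilinear forms}
Let $\tau_zf=f(\cdot-z)$. In pointwise bounds, $L(f_1,\dots,f_n)$ denotes an expression $\int\prod|\tau_{z_j}f_j|\,dm(z)$, where $m$ is a positive measure of mass $O(1)$. For example $|f_{>\mu}|\leq\mu^{-1}L(\p f)$. If $P$ is the convolution with $k$, then the fundamental theorem of calculus and an integration by parts give
\begin{equation}\label{comm}
|[P,a]f|\leq\|zk\|_1\,L(\p a,f),\qquad |[P,a]\p f|\leq(\|k\|_1+\|zk'\|_1)\,L(\p a,f).
\end{equation}
We call $P$ \emph{admissible} if $\|k\|_1+\|zk'\|_1\lesssim1$. Examples are $P_{\leq\mu}$, $P_\lambda$, $\tilde P^\pm_\lambda$, and their finite sums and products.

By $\cM$ we denote any trilinear multiplier whose symbol satisfies $|\p^jm(\xi)|\lesssim\langle\xi\rangle^{-|j|}$ for $\xi\in\R^3$ and all $j$. By the Coifman--Meyer theorem \cite{CM,GT},
\begin{equation}\label{CM}
\|\cM(f_0,f_1,f_2)\|_p\lesssim\prod\|f_j\|_{p_j},\qquad \frac1p=\sum\frac1{p_j},\quad 1<p_j\leq\infty,\quad 1\leq p<\infty.
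\end{equation}

\subsection{Frequency tails}
In place of frequency envelopes we use the operators $A_\mu=\p(\mu+\p)^{-1}$, $\mu\geq1$. The operator $1-A_\mu$ is the convolution with $\mu e^{-\mu z}1_{z>0}$, and $\p(1-A_\mu)=\mu A_\mu$. Hence, in any translation invariant norm,
\begin{equation}\label{mod}
\|A_\mu f\|\approx\sup_{|z|\leq1/\mu}\|\tau_zf-f\|.
\end{equation}
In particular, $A_\mu$ obeys the Leibniz rule in estimates for translation invariant multilinear operators. Also $\|A_\mu f\|_2\approx\inf_{f=f_0+f_1}(\|f_0\|_2+\mu^{-1}\|\p f_1\|_2)$, so this quantity is stable under bi-Lipschitz changes of variable. Finally, from $\|(1-A_\mu)f\|_\infty^2\lesssim\mu\|f\|_2\|A_\mu f\|_2$ we get
\begin{equation}\label{short}
\sup_y\int_y^{y+1/\mu}|f|\lesssim\|A_\mu f\|_2+\mu^{-1}\|f\|_2.
\end{equation}

\section{A rescaled formulation of the results}\label{s:boot}

The map $u\mapsto\bar u(-t)$ preserves our class of equations and replaces $\kappa$ by $\bar\kappa$. So we only consider positive times.

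Let $0<\delta\leq1$ and $\epsilon=\delta^2$, and replace $u$ by $\epsilon^{1-s_0}u(\epsilon^2t,\epsilon x)$. The two equations become
\begin{equation}\label{resc}
iu_t+g(u)u_{xx}=\epsilon^2N(u,\epsilon^{-1}u_x),\qquad
iu_t+g(\epsilon u,u_x)u_{xx}=\epsilon N(\epsilon u,u_x).
\end{equation}
To treat them together we set
\[
p=u,\quad U=p\quad\text{for \eqref{qnls}},\qquad\qquad p=u_x,\quad U=(p,\epsilon u)\quad\text{for \eqref{dqnls}}.
\]
In both cases $g=g(U)$. If the original data has $H^{s_0}$ norm at most $M$, then
\begin{equation}\label{data}
\|U(0)\|_\infty+\delta\|U(0)\|_2+\delta^{-1}\|p_x(0)\|_2\lesssim1 .
\end{equation}
From now on implicit constants may depend on $M$, $g$ and $N$, but not on $\delta$. The product $\|U\|_2\|p_x\|_2$ is scale invariant, so \eqref{data} is not a small data condition.

\begin{theorem}\label{t:apriori}
There is $\delta_0(M)>0$ such that for $\delta\leq\delta_0$, any $H^\infty$ data satisfying \eqref{data} generates a smooth solution of \eqref{resc} on $[0,1]$, with
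\begin{equation}\label{main-bd}
\|U\|_{L^\infty}+\delta\|U\|_{L^\infty L^2}+\delta^{-1}\|p_x\|_S\lesssim1.
\end{equation}
Moreover, for all $k\geq0$ and $\mu\geq1$,
\begin{equation}\label{tail-bd}
\|A_\mu\p_x^kp_x\|_{L^\infty L^2}\leq C_k\big(\|A_\mu\p_x^kp_x(0)\|_2+\mu^{-1}\big),
\end{equation}
where $C_k$ depends only on $k$, $M$, $\delta$ and $\|U(0)\|_{H^{k+1}}$.
\end{theorem}

\begin{theorem}\label{t:lin}
There are $\eta_0(M)>0$ and $C(M)$ with the following property. Let $u$ be as in Theorem~\ref{t:apriori}, and assume that $\delta^{1/2}\leq\eta\leq\eta_0$ and $\|A_1p_x(0)\|_2\leq\eta\delta$. Then any smooth solution $v$ of the linearization of \eqref{resc} around $u$ satisfies
\begin{equation}\label{lin-bd}
\|v\|_{L^\infty L^2}\leq\exp\Big(C+C\delta^{-2}\sum_{\mu\ \mathrm{dyadic}}\|A_\mu p_x(0)\|_2^2\Big)\|v(0)\|_2 .
\end{equation}
\end{theorem}

Theorem~\ref{t:apriori} is proved by a continuity argument. We take a smooth solution on an interval $[0,T_0]\subset[0,1]$, and make the bootstrap assumption
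\begin{equation}\label{boot}
\|U\|_{L^\infty}+\delta\|U\|_{L^\infty L^2}+\delta^{-1}\|p_x\|_S\leq R .
\end{equation}
Constants which may depend on $R$ are indicated by $\lesssim_R$ or $C_R$, and $\delta$ is small depending on $R$. The goal is to prove \eqref{main-bd} with a constant independent of $R$.

\section{A flat and gauged form of the equation}\label{s:flat}

\subsection{Flattening the metric}
This subsection is algebraic, and applies to all smooth solutions of \eqref{resc}. We use the coordinates $(t,y)$, where
\[
y=x+\int_{-\infty}^x\big(g(U)^{-1/2}-1\big)\,dx'.
\]
Unless we say otherwise, $\p=\p_y$, the derivative $\p_t$ is taken at fixed $y$, and multipliers act in $y$. Lebesgue norms in $x$ and $y$ are equivalent, with constants depending on $\|U\|_{L^\infty}$. Set
\[
w=p_y,\qquad W=(w,\epsilon U),\qquad W^+=(w,\epsilon U,\epsilon\bar U).
\]

A \emph{coefficient} $h$ is a smooth function of $U$, with bounds uniform in $\epsilon$. It may change from one occurrence to the next, and we write $h_j$ if it is $O(|U|^j)$. By $hW^k$ we mean a finite sum of monomials of degree $k$ in the components of $W$ and $\bar W$, each with a coefficient. For example $\p h=hW$, and the cubic assumption says that $iU_t+gU_{xx}=h_1W^2$ in the $(t,x)$ coordinates.

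Let $\ell=-\frac12\log g$, and let $\ell_U=h_1$ be its holomorphic gradient. Let $V$ be the time derivative of $y$ at fixed $x$. We define
\[
Z=V-2\Re(i\ell_U\cdot U_y),\qquad \cD=\p_t+Z\p,\qquad \cL=i\cD+\p^2,\qquad \cL_0=i\p_t+\p^2 .
\]
The letter $\cQ$ denotes any sum of terms $hW^2$, $\epsilon hW$ and $ZhW$. The letter $\Phi$ denotes any function of the form $\int_{-\infty}^y(hW^3+\epsilon hW^2)$.

\begin{lemma}\label{l:struct}
a) We have $\cL U=h_1W^2$. The function $Z$ is real, vanishes at $-\infty$, and satisfies
\begin{equation}\label{Zy}
Z_y=h_2|w|^2+\Re\sum q_{jk}W^+_jW^+_k
\end{equation}
with coefficients $q_{jk}$.

b) We have $\p_th=\p(hW)+\cQ$ and $\cL_0W^+=\p\cQ+\cQ$.

c) Let $\phi=\int_{-\infty}^y(\alpha_1w+\alpha_2\bar w+\epsilon h_2)$, with $\alpha_1,\alpha_2$ of type $h_1$. Then
\begin{equation}\label{Dphi}
\cD\phi=i\alpha_1w_y-i\alpha_2\bar w_y+hW^2+\Phi.
\end{equation}
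\end{lemma}

\begin{proof}
a) We have $g\p_x^2=\p^2+\ell_y\p$, and the time derivative at fixed $x$ is $\p_t+V\p$. Hence $(\p_t+V\p)U=iU_{yy}+h_1W^2$. As $V-Z=h_1W$, this gives the equation for $U$. Next, $V_y=(\p_t+V\p)\ell=2\Re(i\ell_U\cdot U_{yy})+h_2W^2$, so
\[
Z_y=-2\Re\big(i\,\p(\ell_U)\cdot U_y\big)+h_2W^2 .
\]
In the first term $|w|^2$ has the coefficient $-2\Re(i\ell_{p\bar p})=0$. Every other quadratic monomial is some $W_j^+W_k^+$ or its conjugate.

b) By (a) we have $\cL_0U=\cQ$. The first identity follows by the chain rule. The second follows from $\cL_0w=\p\cL_0p$ and $\cL_0(\epsilon\bar U)=2\p(\epsilon\bar U_y)-\epsilon\overline{\cL_0U}$.

c) Since $[\p,\cD]=Z_y\p$, we have $\p\cD\phi=\cD\phi_y+hW^3$ and
\[
\cD(\alpha_1w)=\p(\alpha_1\cD p)+\big(w\,\cD\alpha_1-\cD p\,\p\alpha_1\big)+hW^3,\qquad \cD p=iw_y+hW^2 .
\]
We expand the bracket by the chain rule. The terms with $\p_p\alpha_1$ cancel. The factor of $\p_{\bar p}\alpha_1$ is
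\[
w\overline{\cD p}-\bar w\cD p=-i\p|w|^2+hW^3.
\]
For \eqref{dqnls} there is also the component $\epsilon u$, with $\p(\epsilon u)=\epsilon h_1$ and $\cD(\epsilon u)=\epsilon hW+hW^2$. In all cases the bracket has the form $\p(hW^2)+hW^3+\epsilon hW^2$. The term $\alpha_2\bar w$ is treated by conjugation, and $\cD(\epsilon h_2)=\p(\epsilon h_1W)+\epsilon hW^2$ has the same form. It remains to integrate in $y$.
\end{proof}

\subsection{The gauge and the normal form}
The first component of the equation $\cL U=h_1W^2$ reads
\[
\cL p=b_1w^2+b_2|w|^2+b_3\bar w^2+\epsilon b_4w+\epsilon b_5\bar w+\epsilon^2h_3,
\]
with $b_1,b_2,b_3$ of type $h_1$ and $b_4,b_5$ of type $h_2$. Define
\[
\phi=\frac12\int_{-\infty}^y(2b_1w+b_2\bar w+\epsilon b_4).
\]
Differentiating the equation for $p$, and using \eqref{Dphi}, we find
\[
\cL w=2\phi_yw_y+(b_2w+2b_3\bar w+\epsilon b_5)\bar w_y+hW^3,\qquad \cL\phi=b_2\bar w_y+hW^2+\Phi.
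\]
From now on coefficients may also be smooth functions of $\phi$. We still have $\p h=hW$, while $\p_th=\p(hW)+\cQ+h\Phi$. We obtain
\begin{equation}\label{gauged}
\cL(e^{-\phi}w)=e^{-\phi}(\cL w-2\phi_yw_y-w\cL\phi+\phi_y^2w)=\sum k_j\overline{W_j^+}\,\bar w_y+hW^3+h\Phi W
\end{equation}
with coefficients $k_j$.

The remaining derivative terms are nonresonant. Let $\cB$ be the trilinear multiplier with symbol
\[
\frac{i\xi_2}{\Omega},\qquad \Omega=1+\xi_0^2+\xi_1^2+\xi_2^2+(\xi_1+\xi_2)^2 .
\]
It is of type $\cM$, and remains so when one derivative is applied to an input or to the output. Our main unknown is
\[
\tw=e^{-\phi}w+r,\qquad r=\sum\cB(k_j,\overline{W_j^+},\bar w).
\]
To compute $\cL r$ we use $i\p_t\overline{W^+}=\p^2\overline{W^+}+\p\cQ+\cQ$, the formula for $\p_tk_j$, and the identity
\[
-(\xi_0+\xi_1+\xi_2)^2-\xi_1^2-\xi_2^2=-\Omega+1-2\xi_0(\xi_1+\xi_2).
\]
The term $-\Omega$ cancels the sum in \eqref{gauged}. Hence $\cN:=\cL\tw$ is a sum of terms of the types
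\begin{equation}\label{list}
\begin{gathered}
r,\qquad Zr_y,\qquad h\Phi W,\qquad \cM(h,\cQ,W),\qquad \cM(hW,W,W),\\
\cM(h\Phi,W,W),\qquad (1+\p)^{-1}\cM(\cQ,W,W).
\end{gathered}
\end{equation}

\subsection{Source term bounds}

\begin{proposition}\label{p:source}
Assume \eqref{data} and \eqref{boot}. Then
\begin{gather}
\|U\|_{L^\infty}+\|\phi\|_{L^\infty}+\delta\|U\|_{L^\infty L^2}+\delta^{-1}\|\epsilon U\|_S+\delta^{-1}\|\tw(0)\|_2\lesssim1,\label{coef}\\
\|Z\|_{L^\infty}+\|Z_y\|_{L^2}+\|r\|_{S\cap L^2H^1}+\|\cN\|_{S'}\lesssim_R\delta^2.\label{small}
\end{gather}
In addition, $\cL r=\p F_1+F_2$ with $\|F_1\|_{L^2}+\|F_2\|_{S'}\lesssim_R\delta^2$.
\end{proposition}

In particular, all coefficients are bounded independently of $R$.

\begin{proof}
By \eqref{boot} we have $\|W\|_S\lesssim_R\delta$. H\"older's inequality gives
\[
\|Z\|_{L^\infty}+\|\cQ\|_{L^2}\lesssim_R\delta^2,\qquad\|\Phi\|_{L^2L^\infty}\lesssim_R\delta^3.
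\]
At the initial time, $\|\phi(0)\|_\infty\lesssim\|U(0)\|_2\|W(0)\|_2\lesssim1$. The functions $U_{>1}$ and $\phi_{>1}$ are $O_R(\delta)$ in $L^\infty H^1$. By Lemma~\ref{l:struct},
\[
\|\p_tU_{\leq1}\|_{L^1H^1}+\|\p_t\phi_{\leq1}\|_{L^1L^\infty}\lesssim_R\delta.
\]
So $U$ and $\phi$ stay within $O_R(\delta)$ of their initial values, in $L^2\cap L^\infty$ and $L^\infty$ respectively. This gives the first four bounds in \eqref{coef}.

By \eqref{CM}, $r$ is $O_R(\delta^2)$ in $L^2H^1$ and in $L^\infty W^{1,1}\subset S$. This also bounds $\tw(0)$. In \eqref{list}, the terms $\cM(h,\cQ,W)$ and $\cM(hW,W,W)$ are estimated in $L^{4/3}$, and the others in $L^1L^2$. For the last term we use $(1+\p)^{-1}:L^1_y\to L^2_y$. Finally, the sum in \eqref{gauged} equals $\p(hW^2)+hW^3+\epsilon hW^2$, which gives the statement about $\cL r$.
\end{proof}

\section{The mass density-flux relation and bilinear bounds}\label{s:bi}

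In this section and the next we assume \eqref{data} and \eqref{boot}. All statements hold on any subinterval of $[0,T_0]$, with the same constants.

Every smooth function $f$ satisfies
\begin{equation}\label{df}
\p_t|f|^2+\p\big(2\Im(\bar ff_y)+Z|f|^2\big)=\rho(f),\qquad \rho(f):=2\Im(\bar f\cL f)+Z_y|f|^2.
\end{equation}
Adapting a definition from \cite{IT}, we set $[f]^2=\|f\|_{L^\infty L^2}^2+\|\rho(f)\|_{L^1}$. Then
\begin{equation}\label{br}
[f]^2\lesssim\|f(0)\|_2^2+\|f\|_S\|\cL f\|_{S'}+C_R\delta^2\|f\|_{L^4}^2.
\end{equation}
For an admissible multiplier $P$, \eqref{comm} gives
\begin{equation}\label{LPc}
\|[\cL,P]f\|_{L^{4/3}}\lesssim_R\delta^2\|f\|_{L^4}.
\end{equation}
Also $\|[\cL,P]U\|_2\lesssim\|Z\|_\infty\|U_y\|_2$. Together with Proposition~\ref{p:source}, these bounds imply
\begin{equation}\label{energy}
[P\tw]\lesssim\|P\tw(0)\|_2+C_R\delta^{3/2}\lesssim\delta,\qquad [PU]\lesssim\delta^{-1}.
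\end{equation}
The last two bounds do not depend on $R$.

\begin{lemma}\label{l:bi}
Let $b$ be a $\lambda$-wave, and let $a$ have Fourier support in $|\xi|\leq\fc^{-4}\lambda$. Suppose that $\rho(a)=\rho_1+\p\rho_2$ with $|\rho_2|\leq|a|F$. Then, uniformly in $z$,
\[
\lambda\|\tau_za\cdot b\|_{L^2}^2\lesssim\big(\|a\|_{L^\infty L^2}^2+\|\rho_1\|_{L^1}+\|F\|_{L^2}^2\big)[b]^2 .
\]
In particular, $\|\tau_za\cdot b\|_{L^2}\lesssim\lambda^{-1/2}[a][b]$.
\end{lemma}

\begin{proof}
We translate $a,\rho_1,\rho_2,F$ by $z$ without changing the notation. Let
\[
J(t)=\iint_{y'<y}|a(y')|^2|b(y)|^2\,dy'dy.
\]
By \eqref{df},
\[
J'=2\Im\int a\bar b\,\p(\bar ab)+\int(Z-\tau_zZ)|ab|^2+\int\rho_2|b|^2+O\big(\|\rho_1\|_1\|b\|_2^2+\|a\|_2^2\|\rho(b)\|_1\big).
\]
The frequencies of $\bar ab$ have a fixed sign and size at least $\lambda/200$. So the first term has a fixed sign, and size $\gtrsim\lambda\|ab\|_2^2$. It absorbs the second term, because $Z$ is small. By Bernstein's inequality the third term is $\lesssim\lambda^{1/2}\|ab\|_2\|F\|_2\|b\|_2$. Now we integrate in time.
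\end{proof}

For $\lambda>1$, let $\|f\|_{X_\lambda}$ be the best constant in the inequality
\[
\|\tau_zf\cdot b\|_{L^2}\leq\lambda^{-1/2}\|f\|_{X_\lambda}[b],
\]
over all $z$ and all $\lambda$-waves $b$. This norm is translation invariant and monotone in $|f|$. Bernstein's inequality for $b$ shows that
\begin{equation}\label{Xtriv}
\|f\|_{X_\lambda}\lesssim\lambda\|f\|_{L^2}.
\end{equation}

\begin{lemma}\label{l:X}
For $\lambda>1$ and $0<\mu\leq\lambda/2$ we have
\[
\|U\|_{X_\lambda}\lesssim\delta^{-1},\qquad\|r\|_{X_\lambda}\lesssim_R\delta^2,\qquad \|\tw_{\leq\mu}\|_{X_\lambda}+\|P_{\leq\mu}(hW)\|_{X_\lambda}\lesssim\delta .
\]
\end{lemma}

\begin{proof}
Lemma~\ref{l:bi} and \eqref{energy} apply to $U_{\leq\lambda/2}$, $\tw_{\leq\mu}$ and $\tw_{\leq2\lambda/3}$. For $a=r_{\leq\lambda/2}$ we use the lemma with $\rho_2=2\Im(\bar aP_{\leq\lambda/2}F_1)$. Then $\|\rho_1\|_{L^1}\lesssim_R\delta^4$ by Proposition~\ref{p:source} and \eqref{LPc}. For $U_{>\lambda/2}$ and $r_{>\lambda/2}$ we use \eqref{Xtriv}.

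Up to conjugates, $hW=h\tw+hr+h\epsilon U$, and only the first term remains to be estimated. We have
\[
P_{\leq\mu}(h\tw)=P_{\leq\mu}(h\tw_{\leq2\lambda/3})+P_{\leq\mu}(h_{>\lambda/8}\tw_{>2\lambda/3}).
\]
The first part is bounded by $L(\tw_{\leq2\lambda/3})$. The second is bounded by $\lambda^{-1}L(W,\tw)$, so \eqref{Xtriv} applies.
\end{proof}

\section{Lossless Strichartz estimates}\label{s:str}

The result of this section is the following estimate, whose constants do not depend on $R$.

\begin{theorem}\label{t:str}
Every smooth function $f$ satisfies
\begin{equation}\label{str}
\|f\|_S^2+\sum_\lambda\big(\|f_\lambda\|_S+\|\cL f_\lambda\|_{S'}\big)^2\lesssim\|f(0)\|_2^2+\|\cL f\|_{S'}^2,
\end{equation}
as well as
\begin{equation}\label{str-log}
\|f_\lambda\|_{L^2L^\infty}^2\lesssim\log(2\lambda)\big(\|f_\lambda\|_S+\|\cL f_\lambda\|_{S'}\big)^2 .
\end{equation}
\end{theorem}

\subsection{Bounds along tubes}
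Fix a real $\chi\in C_c^\infty(-1,1)$ with $\sum_{k\in\mathbb Z}\chi(\xi-k)^2=1$. Let $\Pi_k=\chi(D-k)$ and $\omega(y)=\langle y\rangle^{-2}$. For a sequence $a=(a_k)$ of space-time functions set
\[
\|a\|_G^2=\sum_k\|a_k^*\|_2^2,\qquad a_k^*(y)=\sup_t|a_k(t,y+2kt)|.
\]
For a single function we write $\|f\|_G=\|(\Pi_kf)\|_G$.

\begin{lemma}\label{l:tubes}
We have
\[
\Big\|\sum_k\Pi_ka_k\Big\|_S\lesssim\|a\|_G,\qquad \Big\|\sum_{|k|\leq n}\Pi_ka_k\Big\|_{L^2L^\infty}^2\lesssim\log(2n)\|a\|_G^2 .
\]
\end{lemma}

\begin{proof}
The $L^\infty L^2$ bound holds by almost orthogonality. Let $b_k=\Pi_ka_k$ and $m_k=\|a_k^*\|_2$. Then $|b_k(t,y)|\lesssim(\omega*a_k^*)(y-2kt)$, and so $\|b_jb_k\|_{L^2}\lesssim\langle j-k\rangle^{-1/2}m_jm_k$.

The integral $\iint b_{k_1}\bar b_{k_2}b_{k_3}\bar b_{k_4}$ vanishes unless $k_1+k_3=k_2+k_4+O(1)$. In that case, order the four indices as $i\leq j\leq j'\leq l$. Then $j+j'=i+l+O(1)$. If $l-i$ is large, then $\{i,l\}$ is, up to $O(1)$, one of the pairs $\{k_1,k_3\}$, $\{k_2,k_4\}$, and both $j'-i$ and $l-j$ are $\gtrsim l-i$. We pair $i$ with $j'$ and $j$ with $l$, and use $m_jm_{j'}\leq m_j^2+m_{j'}^2$. This gives
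\[
\Big\|\sum b_k\Big\|_{L^4}^4\lesssim\sum_jm_j^2\sum_{i\leq j\leq l}\frac{m_im_l}{1+(j-i)+(l-j)}\lesssim\Big(\sum m_j^2\Big)^2
\]
by Hilbert's inequality.

For the last bound we test against $0\leq\theta\in L^2_t$ along a measurable curve $y(t)$. By the Cauchy--Schwarz inequality, it suffices to estimate
\[
\sum_{|k|\leq n}\Big\|\int\theta(t)\,\omega(y(t)-2kt-\cdot)\,dt\Big\|_2^2\lesssim\iint\theta(t)\theta(t')\sum_{|k|\leq n}\omega\big(y(t)-y(t')-2k(t-t')\big)\,dtdt'.
\]
The inner sum is $\lesssim\min(n,|t-t'|^{-1})$, and Schur's test concludes the proof.
\end{proof}

\begin{lemma}\label{l:prop}
Let $Y$ be real, and let $\cL_0f+iYf_y=F$. Then
\[
\|f\|_G^2\lesssim(1+\|Y\|_{L^1L^\infty})\|f\|_{L^\infty L^2}^2+\|F\|_{S'}^2+\iint(\omega*|Y_y|)(\omega*|f|^2)^{\frac12}(\omega*|f_y|^2)^{\frac12}.
\]
\end{lemma}

\begin{proof}
The functions $f_k=\Pi_kf$ solve
\[
(\p_t+2k\p)f_k=i(k^2-kY)f_k+i(\p-ik)^2f_k-Y(\p-ik)f_k-[\Pi_k,Y]f_y-i\Pi_kF,
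\]
and
\[
\|f\|_G^2\leq\|f(0)\|_2^2+\sum_k\iint\big|(\p_t+2k\p)|f_k|^2\big|.
\]
The first term in the equation does not contribute, as $Y$ is real. The next two terms contribute $O((1+\|Y\|_{L^1L^\infty})\|f\|_{L^\infty L^2}^2)$.

For the commutator we use the bound $\sum_k|\hat H(k)|^2\lesssim\int\langle y-y'\rangle^2|H(y')|^2dy'$, which follows from Parseval's identity for the periodization of $H$. Since $|Y(y)-Y(y')|\leq\langle y-y'\rangle^2(\omega*|Y_y|)(y)$ and $\hat\chi$ decays rapidly, we obtain
\[
\sum|f_k|^2\lesssim\omega*|f|^2,\qquad\sum|[\Pi_k,Y]f_y|^2\lesssim(\omega*|Y_y|)^2\,\omega*|f_y|^2 .
\]

Finally, $\sum\iint|f_k||\Pi_kF|=\iint F\,\overline{\sum\Pi_ka_k}$ for suitable $a_k$ with $|a_k|=|f_k|$. By Lemma~\ref{l:tubes} this is $\lesssim\|F\|_{S'}\|f\|_G$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:str}}
We cannot take $Y=Z$ in Lemma~\ref{l:prop}, because the coefficients $q_{jk}$ in \eqref{Zy} need not vanish at $U=0$. So we first remove the high frequency part of these terms, which oscillates in time.

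Let $\lambda\geq8$. Let $\cB_\lambda$ be the trilinear multiplier with symbol
\[
i\,\frac{1-\chi_0(2\xi_0/\lambda)\chi_0(2\xi_1/\lambda)\chi_0(2\xi_2/\lambda)}{\xi_0^2+\xi_1^2+\xi_2^2}.
\]
A dyadic decomposition of the symbol shows that $\cB_\lambda$ is bounded by $\lambda^{-2}L$. With one derivative on an input or on the output, it is bounded by $\lambda^{-1}L$. Set
\[
\beta=\Re\sum\int_{-\infty}^y\cB_\lambda(q_{jk},W_j^+,W_k^+),\qquad Y=Z-\beta_t.
\]
Using $\|\beta_y\|_\infty\leq\|\beta_{yy}\|_1$, we get
\begin{equation}\label{beta}
\lambda^2\|\beta\|_{L^\infty}+\lambda\|\beta_y\|_{L^\infty}+\lambda^2\|\beta_y\|_{L^2}+\lambda\|\beta_{yy}\|_{L^2}\lesssim_R\delta^2.
\end{equation}
By Lemma~\ref{l:struct}(b), with $P=P_{\leq\lambda/2}$,
\[
\p_t\cB_\lambda(q,W_j^+,W_k^+)=qW_j^+W_k^+-Pq\,PW_j^+\,PW_k^++E,
\]
where
\[
\lambda|E|\lesssim L(W,W,W)+L(\cQ,W)+L(\cQ,W,W).
\]
Thus $\|E\|_{L^1}\lesssim_R\delta^3/\lambda$. In the first term of \eqref{Zy} we use $|w|\lesssim|P\tw|+|r|+|\tw_{>\lambda/2}|$. By Lemma~\ref{l:X} and \eqref{energy},
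\[
\|U\tw_{>\lambda/2}\|_{L^2}\lesssim\sum_{\nu>\lambda/4}\sum_\pm\nu^{-1/2}\|U\|_{X_\nu}[\tw_\nu^\pm]\lesssim\lambda^{-1/2}.
\]
Altogether, with $m=|P\tw|+|r|+|PW|$, we have shown that
\begin{equation}\label{Yy}
|Y_y|\lesssim m^2+e,\qquad\|m\|_{X_\lambda}+\|m\|_{L^2}\lesssim_R\delta,\qquad\|e\|_{L^1}\lesssim\lambda^{-1}.
\end{equation}
Since $Y$ vanishes at $-\infty$, it follows that $\|Y\|_{L^1L^\infty}\lesssim1$.

Now let $b$ be a $\lambda$-wave, and set $b'=b+\beta b_y$. Then $|b'|+\lambda^{-1}|b'_y|\lesssim L(b)$, and
\[
(\cL_0+iY\p)b'=\cL b+\beta\p\cL_0b+2\beta_yb_{yy}+\beta_{yy}b_y+iY\p(\beta b_y).
\]
The function $\cL_0b=\cL b-iZb_y$ is localized at frequency $\lambda$. So by \eqref{beta} the right hand side has $S'$ norm $\lesssim\|\cL b\|_{S'}+C_R\delta^2\|b\|_S$. By \eqref{Yy}, the last term in Lemma~\ref{l:prop} is bounded by
\[
\lambda\sup_z\|\tau_zm\cdot b\|_{L^2}^2+\lambda\|e\|_{L^1}\|b\|_{L^\infty L^2}^2\lesssim[b]^2 .
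\]
Therefore
\[
\|b\|_S\lesssim\|b'\|_S\lesssim\|b'\|_G\lesssim[b]+\|\cL b\|_{S'}+C_R\delta^2\|b\|_S.
\]
Combining this with \eqref{br}, we obtain
\[
\|b\|_S+\|b'\|_G\lesssim\|b(0)\|_2+\|\cL b\|_{S'}.
\]

We apply this bound to $b=f_\lambda^\pm$, and use \eqref{LPc}. Since $b=P_{\leq2\lambda}(b'-\beta b_y)$, Lemma~\ref{l:tubes} and Bernstein's inequality give \eqref{str-log}. We also get
\begin{equation}\label{dyad}
\|f_\lambda\|_S\lesssim\|f_\lambda(0)\|_2+\|\cL f_\lambda\|_{S'}.
\end{equation}
For $\lambda<8$, both bounds follow from Bernstein's inequality and \eqref{br}.

It remains to sum in $\lambda$. By \eqref{LP} and \eqref{dyad}, it suffices to prove that
\[
\sum_\lambda\|[Z\p,P_\lambda]f\|_{L^{4/3}}^2\lesssim_R\delta^4\sum_\nu\|f_\nu\|_{L^4}^2 .
\]
We split $f=\sum f_\nu$. If $\nu$ and $\lambda$ are not separated, we use \eqref{LPc}. Otherwise the commutator equals $-P_\lambda(Z\p f_\nu)$, and $Z$ can be localized at frequencies comparable to $\max(\nu,\lambda)$. For $\nu<\lambda$ this gives the bound $C_R(\nu/\lambda)\delta^2\|f_\nu\|_{L^4}$, and Schur's test applies. For fixed $\nu$, the $\ell^2$ sum over $\lambda<\nu$ is $\lesssim\|P_{\approx\nu}Z_y\|_{L^2}\|f_\nu\|_{L^4}$ by the Littlewood--Paley inequality. This is summed in $\nu$ by the Cauchy--Schwarz inequality. \qed

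\section{The local well-posedness result}\label{s:lwp}

\textbf{STEP 1: Closing the bootstrap.}
By Theorem~\ref{t:str} and Proposition~\ref{p:source},
\[
\|w\|_S\lesssim\|\tw\|_S+\|r\|_S\lesssim\delta+C_R\delta^2.
\]
With \eqref{coef}, this proves \eqref{main-bd} with a constant independent of $R$. We fix $R$ much larger than this constant, and then take $\delta_0$ small. By continuity in $T_0$, the bound \eqref{main-bd} holds for as long as the smooth solution exists in $[0,1]$. From now on $R$ depends only on $M$, and we omit it.

\bigskip
\textbf{STEP 2: Frequency tails and higher regularity.}
A direct computation gives $[Z\p,A_\mu]=-(1-A_\mu)Z_yA_\mu$. This term can be absorbed in \eqref{str}, so
\begin{equation}\label{Astr}
\|A_\mu f\|_S+\|\cL A_\mu f\|_{S'}\lesssim\|A_\mu f(0)\|_2+\|A_\mu\cL f\|_{S'}.
\end{equation}

Let $\Gamma=\|A_\mu W\|_S+\delta/\mu$. By \eqref{mod} and \eqref{short}, every coefficient satisfies $\|A_\mu h\|_{L^\infty}\lesssim\Gamma$. The functions $Z$, $\Phi$, $r$ and $\cN$ are translation invariant multilinear expressions in coefficients and in $W$. So we may repeat the proof of \eqref{small} with the Leibniz rule, and obtain
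\[
\|A_\mu\cN\|_{S'}+\|A_\mu r\|_S\lesssim\delta\Gamma.
\]
In the same way $\|A_\mu\tw(0)\|_2\lesssim\|A_\mu p_x(0)\|_2+\delta\Gamma$ and $\|A_\mu W\|_S\lesssim\|A_\mu\tw\|_S+\delta\Gamma$. Here $A_\mu p_x$ may be computed in either coordinate. We apply \eqref{Astr} to $\tw$, and absorb $\delta\|A_\mu W\|_S$. With the notation
\[
c_\lambda=\|\tw_\lambda\|_S+\|\cL\tw_\lambda\|_{S'},
\]
the result is
\begin{equation}\label{env}
\|A_\mu W\|_S+\|A_\mu\tw\|_S+\Big(\sum_{\lambda\geq\mu,\,\lambda>1}c_\lambda^2\Big)^{1/2}\lesssim\|A_\mu p_x(0)\|_2+\delta^2/\mu .
\end{equation}
For the third term we have applied \eqref{str} to $A_\mu\tw$, and \eqref{LPc} to the multipliers $\tilde P_\lambda^\pm A_\mu^{-1}$, which are admissible for $\lambda\geq\mu$. Since $p_x=g^{-1/2}w$, this proves \eqref{tail-bd} for $k=0$. Multiplying by $\mu$ and letting $\mu\to\infty$, we also bound $\|\p W\|_S$.

Let $k\geq1$, and assume inductively that $\|\p^jW\|_S\leq C_k$ for $j\leq k$. Then $\|\p^jh\|_{L^\infty}\leq C_k$ for $j\leq k$. We apply \eqref{Astr} to $\p^k\tw$. Its source term is $\p^k\cN$ plus a sum of products $\p^jZ_y\,\p^{k-j}\tw$. After expanding with \eqref{mod} and the Leibniz rule, each term carries $k$ derivatives and one difference $\tau_z-1$. There are two cases.
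\begin{itemize}
\item The difference falls on a factor with fewer than $k$ derivatives. Then it costs one more derivative and gains $\mu^{-1}$, so the term is at most $C_k/\mu$.
\item The difference and all derivatives fall on the same factor. That factor is $\lesssim\|A_\mu\p^kW\|_S+C_k/\mu$; for a coefficient we use \eqref{short} here. The other factors supply a gain of $\delta$, as before.
\end{itemize}
The same alternative applies to the relation between $\p^kw$ and $\p^k\tw$. Hence
\[
\|A_\mu\p^kW\|_S\lesssim\|A_\mu\p^kW(0)\|_2+C_k/\mu .
\]
Letting $\mu\to\infty$ closes the induction. The function $\p^kw-g^{(k+1)/2}\p_x^kp_x$ is bounded in $H^1$ by $C_k$, so \eqref{tail-bd} follows.

All Sobolev norms of $u$, and hence of $u_t$, are now bounded. So $u(t)$ has a limit in $H^\infty$ at the end of any interval of existence in $[0,1]$, and Theorem~\ref{t:mmt} extends it. This completes the proof of Theorem~\ref{t:apriori}.

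\bigskip
\textbf{STEP 3: The linearized equation. Proof of Theorem~\ref{t:lin}.}
We linearize \eqref{resc} in the $(t,x)$ coordinates, and write the result in the coordinates $(t,y)$ determined by $u$. This gives
\begin{equation}\label{lin}
\cL v=Bv_y+B'_yv+B''v .
\end{equation}
Here $B,B',B''$ are real linear maps of $\C$, with entries $h_1W$, $h_1W$ and $hW^2$ respectively, whose coefficients depend only on $U$. The term $B'_y$ comes from the variation of $g$ in \eqref{qnls}, and is absent for \eqref{dqnls}.

The entries of $B$ and $B'$ are sums of terms
\begin{equation}\label{hf}
h_1f,\qquad f\in\{\tw,\,r,\,\epsilon U\}\text{ or a conjugate},
\end{equation}
and $\|h_1\|_{X_\lambda}\lesssim\delta^{-1}$ by Lemma~\ref{l:X}. By \eqref{env}, \eqref{energy} and the hypothesis of the theorem, for $\lambda>1$ we have
\begin{equation}\label{eta}
[\tw_\lambda^\pm]\lesssim c_\lambda\lesssim\eta\delta,\qquad \|P_{>1}\tw_{\leq\lambda/2}\|_{X_\lambda}+\|P_{>1}\epsilon U_{\leq\lambda/2}\|_{X_\lambda}\lesssim\eta\delta.
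\end{equation}
For the last term we used $|P_{>1}U_{\leq\lambda/2}|\leq L(P_{\leq\lambda/2}(hW))$.

\medskip
\emph{(i) Subdividing the time interval.} For $I\subset[0,1]$ define the additive quantity
\[
\sigma(I)=\sum_{\lambda>1}\Big(\|\tw_\lambda\|_{L^2(I;L^\infty)}^2+\lambda\log(2\lambda)\|(B_\lambda,B'_\lambda)\|_{L^2(I\times\R)}^2\Big).
\]
Let $\lambda\geq8$. In \eqref{hf}, the terms $h_1r$, $h_1\epsilon U$ and $(P_{>\lambda/8}h_1)\tw$ contribute $O(\lambda^{-1})$ to $\|B_\lambda\|_{L^2}$. In the remaining term $\tw$ is at frequencies $\nu\approx\lambda$, and the contribution is $\lesssim\lambda^{-1/2}\delta^{-1}\sum_{\nu\approx\lambda}c_\nu$. For $\lambda<8$ we use $\|B\|_{L^2}\lesssim\delta$. The same bounds hold for $B'$. By \eqref{str-log} and \eqref{env},
\[
\sigma([0,1])\lesssim1+\delta^{-2}\sum_{\lambda>1}\log(2\lambda)c_\lambda^2\lesssim1+\delta^{-2}\sum_\mu\|A_\mu p_x(0)\|_2^2.
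\]
So \eqref{lin-bd} will follow by iteration, once we find $\theta=\theta(M)>0$ such that
\begin{equation}\label{goal}
\|v\|_{L^\infty(I;L^2)}\lesssim\|v(t_0)\|_2\qquad\text{whenever }I=[t_0,t_1],\quad\sigma(I)\leq\theta^2.
\end{equation}
For the rest of this step all norms are taken on such an interval.

\medskip
\emph{(ii) Removing the smooth part of $B$.} Write $B_{\leq1}f=\gamma_1f+\gamma_2\bar f$, and set $\psi=\frac12\int_{-\infty}^y\gamma_1$. Then $\|\psi\|_{L^\infty}\lesssim1$. The functions $\gamma_j$ and their $y$ derivatives are $O(\delta)$ in $L^\infty$. By \eqref{Dphi}, $\p_t\psi$ and $\p_t\gamma_j$ are $O(\delta)$ in $L^2L^\infty$. Define $\zeta_1^+=v_1$, $\zeta_1^-=0$, and
\[
\zeta_\lambda^\pm=\tilde P_\lambda^\pm\Big(e^{-\psi}\big(v_\lambda-\tfrac12\gamma_2\p^{-1}\bar v_\lambda\big)\Big),\qquad\lambda>1.
\]
By \eqref{comm}, $|\zeta_\lambda^++\zeta_\lambda^--e^{-\psi}v_\lambda|\lesssim\delta L(v_\lambda)$ for $\lambda>1$. Iterating this inequality gives $|v_\lambda|\lesssim L(\zeta_\lambda^+)+L(\zeta_\lambda^-)$. Set
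\[
d_\lambda=[\zeta_\lambda^+]+[\zeta_\lambda^-],\qquad d^2=\sum d_\lambda^2.
\]
The sum is finite because $v$ is smooth, and $\|v\|_{L^\infty L^2}\lesssim d$.

For separated $\nu$ and $\lambda$, Lemma~\ref{l:bi} gives
\begin{equation}\label{vv}
\|\tau_zv_\nu\cdot v_\lambda\|_{L^2}\lesssim(\nu+\lambda)^{-\frac12}d_\nu d_\lambda,\qquad\|\tau_z\tw_\nu\cdot v_\lambda\|_{L^2}\lesssim(\nu+\lambda)^{-\frac12}c_\nu d_\lambda .
\end{equation}
Let $\bW=|\tw|+|r|+\epsilon|U|\gtrsim|W|$, and $e_\lambda=\sup_z\|\tau_z\bW\cdot v_\lambda\|_{L^2}$. We estimate $r$ and $\epsilon U$ in $X_\lambda$, the pieces $\tw_\nu$ separated from $\lambda$ by \eqref{vv}, and the other pieces in $L^2L^\infty$. At frequency one we use Bernstein's inequality. This yields
\begin{equation}\label{esum}
e_\lambda\lesssim\Big(\delta\lambda^{-1/4}+\sum_{\nu\approx\lambda,\,\nu>1}\|\tw_\nu\|_{L^2L^\infty}\Big)d_\lambda,\qquad\sum e_\lambda\lesssim(\delta+\theta)d.
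\end{equation}

Let $F_\lambda=\cL v_\lambda-B_{\leq1}\p v_\lambda$. Since $\cL_0\p^{-1}\bar v_\lambda=2\p\bar v_\lambda-\p^{-1}\overline{\cL_0v_\lambda}$, the correction in $\zeta_\lambda^\pm$ cancels $\gamma_2\p\bar v_\lambda$. The factor $e^{-\psi}$ cancels $\gamma_1\p v_\lambda$. All other terms have order at most zero, so
\[
|\cL\zeta_\lambda^\pm|\lesssim L(F_\lambda)+m(t)L(v_\lambda)+L(W,W,v_\lambda),\qquad\|m\|_{L^1_t}\lesssim\delta.
\]
By \eqref{df} we conclude that
\begin{equation}\label{dl}
d_\lambda^2\lesssim\|v_\lambda(t_0)\|_2^2+\delta d_\lambda^2+e_\lambda^2+\sup_z\|\tau_zF_\lambda\cdot v_\lambda\|_{L^1}.
\end{equation}

\medskip
\emph{(iii) The source terms.} We claim that the last term in \eqref{dl} sums to $O((\eta+\theta)d^2)$. With \eqref{esum}, this gives \eqref{goal} for small $\eta_0$ and $\theta$. We have
\[
F_\lambda=\big(i[Z\p,P_\lambda]v+P_\lambda B''v\big)+\big([P_\lambda,B_{\leq1}]\p v+P_\lambda(\p B'_{\leq1})v\big)+\sum_\nu F_{\lambda\nu},
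\]
where
\[
F_{\lambda\nu}=P_\lambda\big(B_{>1}\p v_\nu+(\p B'_{>1})v_\nu\big).
\]
The first bracket is bounded by $L(W,W,v)$, and contributes $(\sum e_\lambda)^2$. The second only involves frequencies $\nu\approx\lambda$ of $v$, and contributes $\delta d^2$. For $F_{\lambda\nu}$ there are two cases.

\smallskip
\emph{Separated frequencies.} Here $B$ and $B'$ can be localized at frequencies $\mu\approx\max(\nu,\lambda)$, $\mu>1$. By \eqref{vv} the total contribution is bounded by
\[
\sum_{\mu>1}\mu^{1/2}\|(B_\mu,B'_\mu)\|_{L^2}\sum_{\lambda\approx\mu}d_\lambda\sum_{\nu\lesssim\mu}d_\nu\lesssim\theta d^2,
\]
since $\sum_{\nu\lesssim\mu}d_\nu\lesssim(\log2\mu)^{1/2}d$.

\smallskip
\emph{Frequencies which are not separated.} If $\lambda<8$, Bernstein's inequality gives the bound $\delta d_\nu d_\lambda$. Let $\lambda\geq8$. Because $\fc$ is close to one, the only relevant frequencies of $B$ and $B'$ are $|\xi|\leq\lambda/8$ and $1.9\lambda\leq|\xi|\leq2.1\lambda$. So $F_{\lambda\nu}$ is bounded by a sum of terms $\lambda L(P(h_1f),v_\nu)$, with $h_1f$ as in \eqref{hf}. Here either $P=P_{>1}P_{\leq\lambda/8}$, or $P=P_\mu$ with $1.8\lambda<\mu<2.2\lambda$. It suffices to show that
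\begin{equation}\label{bal}
\lambda\|L(P(h_1f),v_\nu,v_\lambda)\|_{L^1}\lesssim\eta\,d_\nu d_\lambda+e_\nu e_\lambda.
\end{equation}
For $f=r$ this follows from $\|h_1\|_{X_\nu}\|r\|_{X_\lambda}\lesssim\delta$. For the other two choices of $f$ we replace $h_1$ by $h_<=P_{\leq\lambda/8}h_1$. The error in $P(h_1f)$ is bounded by $\lambda^{-1}L(\bW,\bW)$, and contributes $e_\nu e_\lambda$.

Suppose that $P=P_\mu$. Then $f$ can be localized at frequencies between $1.5\lambda$ and $3\lambda$. If $f=\epsilon U$, we again get the bound $\lambda^{-1}L(\bW,\bW)$. If $f=\tw$, we pair $h_<$ with $v_\nu$ and $f$ with $v_\lambda$. By \eqref{vv} and \eqref{eta} this gives $\delta^{-1}\cdot\eta\delta\,d_\nu d_\lambda$.

Suppose that $P=P_{>1}P_{\leq\lambda/8}$. Then $f$ can be replaced by $f_<=f_{\leq\lambda/2}$. By \eqref{comm},
\[
|P_{>1}(h_<f_<)|\leq|h_<||P_{>1}f_<|+L(\p h_<,f_<).
\]
By \eqref{eta} and Lemma~\ref{l:X}, we have $\|h_<\|_{X_\nu}\|P_{>1}f_<\|_{X_\lambda}\lesssim\eta$ and $\|\p h_<\|_{X_\nu}\|f_<\|_{X_\lambda}\lesssim\delta^2$. This proves \eqref{bal}, and completes the proof of Theorem~\ref{t:lin}.

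\bigskip
\textbf{STEP 4: Stability of smooth solutions.}
The next lemma is a weighted energy estimate of classical type. The parameter $\alpha$ will be needed in Section~\ref{s:ill}. We work in the $(t,x)$ coordinates.

\begin{lemma}\label{l:stab}
Let $k\geq4$ and $0<\epsilon\leq\alpha\leq1$. Let $u$ be a smooth solution of \eqref{resc} on $[0,T]$, and let $u^a$ be a smooth function which solves \eqref{resc} with an error $E$. Assume that on $[0,T]$
\[
\|u^a\|_{W^{k+2,\infty}}+\|u^a\|_{H^2}^2+\|u-u^a\|_{H^k}\leq C_0\alpha.
\]
Then, with $C=C(C_0,k)$,
\[
\|u-u^a\|_{L^\infty H^k}\leq Ce^{C\alpha^2T}\big(\|(u-u^a)(0)\|_{H^k}+\|E\|_{L^1H^k}\big).
\]
\end{lemma}

\begin{proof}
Let $v=u-u^a$ and $f=\p_x^kv$. Then
\[
if_t+\p_x(gf_x)=\gamma_1f_x+\gamma_2\bar f_x+F,
\]
where $g$ and $\gamma_j=h_1W$ are evaluated at $u$. Apart from $\p_x^kE$, each term of $F$ is at least cubic in $u^a$ and $v$. It contains a factor $v$, no factor $v$ has more than $k$ derivatives, and at most one has exactly $k$. Hence $\|F\|_2\lesssim\alpha^2\|v\|_{H^k}+\|E\|_{H^k}$.

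Let $\psi=-\int_{-\infty}^x g^{-1}\Re\gamma_1$. We have $|U|+|W|+|W_y|\lesssim\alpha$ and $\|U\|_2^2+\|W\|_2^2\lesssim\alpha$. So $\psi$ is bounded, and \eqref{Dphi} gives $|\psi_t|\lesssim\alpha^2$. In the time derivative of $\int e^\psi|f|^2$, the terms containing $\Im(\bar ff_x)$ cancel by the choice of $\psi$. The other first order terms contain $\p_x|f|^2$ or $\p_x(\bar f^2)$, and we integrate them by parts. We also have
\[
\|iv_t+v_{xx}\|_2\lesssim\alpha^2\|v\|_{H^2}+\|E\|_2.
\]
Therefore $\mathcal E=\|v\|_2^2+\int e^\psi|f|^2\approx\|v\|_{H^k}^2$ satisfies $\mathcal E'\lesssim\alpha^2\mathcal E+\|E\|_{H^k}\mathcal E^{1/2}$, and Gronwall's inequality applies.
\end{proof}

\bigskip
\textbf{STEP 5: Conclusion. Proof of Theorems~\ref{t:local} and \ref{t:global}.}
We return to the original variables, and set $T=\delta_0^4$. By Theorem~\ref{t:apriori}, smooth solutions exist on $[0,T]$. For integers $j\geq s_0$ they satisfy $\|u\|_{L^\infty H^j}\leq C(\|u_0\|_{H^j})$ and
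\[
\|A_\mu\p_x^ju\|_{L^\infty L^2}\leq C(\|u_0\|_{H^j})\big(\|A_\mu\p_x^ju_0\|_2+\mu^{-1}\big).
\]
For $0<\gamma<1$ we have $\|f\|_{H^\gamma}^2\approx\sum_\mu\mu^{2\gamma}\|A_\mu f\|_2^2$. So we obtain the $H^s$ bound in (i) for all $s\geq s_0$. We also obtain
\begin{equation}\label{tight}
\lim_{n\to\infty}\|P_{>n}u\|_{L^\infty H^s}=0,\qquad\text{uniformly for $u_0$ in a precompact subset of $H^s$.}
\end{equation}

Consider a line segment of smooth data. By Lemma~\ref{l:stab} with $\alpha=\epsilon=1$, the solution is a Lipschitz function of the parameter, with values in every space-time Sobolev space. So it is differentiable almost everywhere, and its derivative is a smooth solution of the linearized equation. We may therefore integrate \eqref{lin-bd} along segments.

Given $M'$, let $\eta\leq\eta_0(M')$ and $\delta\leq\min(\delta_0(M'),\eta^2)$, and define
\[
\mathcal K=\{u_0\in H^\infty:\ \|u_0\|_{H^{s_0}}\leq M',\ \|A_{1/\epsilon}\p_x^{s_0}u_0\|_2\leq\eta\}.
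\]
This set is convex and invariant under the operators $P_{\leq n}$. For data in $\mathcal K$, Theorem~\ref{t:lin} applies on $[0,\epsilon^2]$, with the constant
\begin{equation}\label{const}
\exp\Big(C+C\sum_\mu\|A_{\mu/\epsilon}\p_x^{s_0}u_0\|_2^2\Big).
\end{equation}
If the data has frequencies at most $4n$, $n\geq1$, then the sum is $\lesssim1+\eta^2\log n$. We fix $\eta=\eta(M')$ so that \eqref{const} is $\lesssim n^{1/2}$ for such data.

For $u_0\in\mathcal K$, let $u^{(n)}$ be the solution with data $P_{\leq n}u_0$. On $[0,\epsilon^2]$ we get
\[
\|u^{(2n)}-u^{(n)}\|_{L^\infty L^2}\lesssim n^{1/2}n^{-1}.
\]
By Lemma~\ref{l:stab}, $u^{(n)}\to u$. Hence, for $u_0,u_0'\in\mathcal K$,
\begin{equation}\label{holder}
\|u-u'\|_{L^\infty(0,\epsilon^2;L^2)}\lesssim\inf_{n\geq1}\big(n^{-1/2}+n^{1/2}\|u_0-u_0'\|_2\big)\lesssim\|u_0-u_0'\|_2^{1/2}.
\end{equation}

Now let $u_0^m\in H^\infty$ converge to $u_0$ in $H^s$. By \eqref{tight}, we can choose $M'$, $\eta$ and then $\delta$ so that $u^m(t)\in\mathcal K$ for all large $m$ and all $t\in[0,T]$. Applying \eqref{holder} a finite number of times, we see that $u^m$ is a Cauchy sequence in $C([0,T];L^2)$. By \eqref{tight} it converges in $C([0,T];H^s)$.

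The limit $u$ does not depend on the sequence. It solves the equation in the sense of distributions, where for \eqref{qnls} we write $gu_{xx}=\p_x(gu_x)-g_xu_x$. It also inherits the $H^s$ and $L^4$ bounds. Continuous dependence follows from this convergence by a diagonal argument.

If $s>s_0$, then on a bounded subset of $H^s$ we have $\|A_\mu\p_x^{s_0}u(t)\|_2\lesssim\mu^{-\min(1,s-s_0)}$. So a single $\delta$ works for all these solutions, and \eqref{const} is bounded. This gives \eqref{lip}, and completes the proof of Theorem~\ref{t:local}.

Finally, smooth solutions of \eqref{ham} conserve the mass $\int|u|^2$ and the Hamiltonian
\[
\int g(|u|^2)|u_x|^2+F(|u|^2)\,dx.
\]
By continuous dependence, so do $H^1$ solutions. Since $q<3$, these two quantities bound the $H^1$ norm, by the Gagliardo--Nirenberg inequality. Theorem~\ref{t:global} follows by iterating Theorem~\ref{t:local}. \qed

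\section{Wave packets and the ill-posedness result}\label{s:ill}

Here we prove Theorem~\ref{t:ill}. By time reversal we may assume that $\Im\kappa\geq0$. The envelope of our wave packets will solve
\begin{equation}\label{nls}
iV_T+V_{XX}=\kappa|V|^2V .
\end{equation}

\begin{lemma}\label{l:nls}
Let $\kappa\neq0$, $\Im\kappa\geq0$ and $K'>1$. There are $T_1>0$ and smooth solutions $V,V'$ of \eqref{nls} on $[0,T_1]$, with Schwartz data, such that
\[
\|(V-V')(T_1)\|_2\geq K'\|(V-V')(0)\|_2>0.
\]
If $\Im\kappa>0$, we can take $V'=0$.
\end{lemma}

\begin{proof}
We follow \cite{CCT}. Let $\varphi=e^{-X^2}$, and first omit the term $V_{XX}$. If $\Im\kappa>0$, the solution with data $\varphi$ has
\[
|V|^2=\frac{\varphi^2}{1-2T\varphi^2\Im\kappa},
\]
and its $L^2$ norm tends to infinity as $T\uparrow(2\Im\kappa)^{-1}$. If $\kappa$ is real, we have the solutions $V_a=a\varphi e^{-i\kappa Ta^2\varphi^2}$, and $\|\p_aV_a\|_2\to\infty$ at $a=1$ as $T\to\infty$. In both cases the conclusion holds for the ODE, with $2K'$ in place of $K'$.

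Now add the term $\theta^2V_{XX}$, keeping the data and $T_1$ fixed. By Duhamel's formula and Gronwall's inequality in $H^1$, for small $\theta$ the solutions exist on $[0,T_1]$, are smooth, and change by $O(\theta^2)$. Replacing $X$ by $\theta X$ gives solutions of \eqref{nls} with the same ratio of norms.
\end{proof}

\textbf{I. The approximate solution.} Fix $\gamma\in(0,1)$ with $\gamma>1-2(s_0-s)$. This is possible exactly because $s<s_0$. Let $\lambda\to\infty$, $\epsilon=1/\lambda$ and $\alpha=\lambda^{-\gamma}\geq\epsilon$. Given $V$ as in the lemma, set
\[
u^a=\alpha Ve^{i(x-t)}+\alpha^3\sum_{j=-3,-1,3}V_je^{ij(x-t)},
\]
where $V$ and $V_j$ are evaluated at $(\alpha^2t,\alpha(x-2t))$.

Write \eqref{resc} as $iu_t+u_{xx}=\mathcal F(u)$. Since $\epsilon\leq\alpha$, Taylor's formula gives
\[
\mathcal F(u^a)=\alpha^3\sum_{j=\pm1,\pm3}n_j(V,\bar V)e^{ij(x-t)}+O_{H^4}(\alpha^{7/2}).
\]
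Here the $n_j$ are cubic monomials, and $n_1=\kappa|V|^2V$ by the definition of $\kappa$. We choose $V_j=n_j/(j-j^2)$. By \eqref{nls}, $u^a$ then solves \eqref{resc} with an error $O(\alpha^{7/2})$ in $H^4$.

Let $u$ be the solution with data $u^a(0)$. It remains smooth while its $H^{s_0}$ norm is bounded. So Lemma~\ref{l:stab} and a continuity argument show that it exists on $[0,T_1\alpha^{-2}]$, with
\begin{equation}\label{approx}
\|u-u^a\|_{L^\infty H^4}\lesssim\alpha^{3/2}.
\end{equation}
This error is negligible compared to the leading term of $u^a$, whose $L^2$ norm is $\alpha^{1/2}\|V\|_2$.

\medskip
\textbf{II. Proof of part (b).} We undo the scaling, replacing $u$ by $\lambda^{1-s_0}u(\lambda^2t,\lambda x)$. The final time becomes $t_1=T_1(\alpha\lambda)^{-2}$, which tends to $0$. By the choice of $\gamma$,
\[
m_\lambda:=\lambda^{s-s_0+\frac12}\alpha^{\frac12}\to0 .
\]
The Fourier transform of the approximate solution is concentrated at $\pm\lambda$ and $\pm3\lambda$, with rapid decay on the scale $\alpha\lambda$. Together with \eqref{approx}, this shows that $\|u\|_{L^\infty(0,t_1;H^s)}\to0$.

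We apply the construction to both $V$ and $V'$, with $K'=2K$. By \eqref{approx}, the ratio of the $L^2$ norms of $u-u'$ at the times $t_1$ and $0$ converges to the corresponding ratio for $V-V'$. This proves part (b).

\medskip
\textbf{III. Proof of part (a).} Now $V'=0$. For large $\lambda$ we have
\[
\|u(0)\|_{H^s}\leq C_sm_\lambda\|V(0)\|_2,\qquad\|u(t_1)\|_{H^s}\geq C_s^{-1}m_\lambda\|V(T_1)\|_2,
\]
where for the second bound we restrict to $\lambda/2\leq|\xi|\leq2\lambda$ and use \eqref{approx}. We take $K'=8C_s^2K^2$, and fix $\lambda$ so large that $t_1\leq1/K$ and $\|u(0)\|_{H^s}\leq1/(4K)$. Then we choose an integer $J$ with
\[
\frac1{4K}\leq\sqrt J\,\|u(0)\|_{H^s}\leq\frac1{2K}.
\]
It follows that $\sqrt J\|u(t_1)\|_{H^s}\geq2K$.

Consider the superposition $u^D=\sum_{j=1}^J\tau_{jD}u$. As $D\to\infty$, it solves \eqref{qnls} with an error which tends to $0$ in $L^1H^4$, and $\|u^D(t)\|_{H^s}\to\sqrt J\|u(t)\|_{H^s}$. Lemma~\ref{l:stab} applies with $\alpha=\epsilon=1$, and with constants independent of $D$. So for large $D$ the solution with data $u^D(0)$ exists on $[0,t_1]$, and differs from $u^D$ by $o(1)$ in $H^4$. This solution has the required properties. \qed

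\end{document}
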